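\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Cl}{\mathscr{C}}
\newcommand{\ALN}{\mathscr{Y}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ASL}{\operatorname{ASL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\piphys}{\pi_{\mathrm{phys}}}
\newcommand{\piint}{\pi_{\mathrm{int}}}

\title[Cut-and-project structure of invariant random sets]
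{Cut-and-project structure of invariant random sets: finite local complexity and the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
R\"uhr, Smilansky and Weiss classified the $\SL_d(\R)$-invariant measures on
irreducible cut-and-project sets. We show that the cut-and-project structure
need not be assumed. For every $d\geq 2$, a random set of finite local
complexity whose law is invariant under $\SL_d(\R)$, or only under a certain
$d$-dimensional solvable subgroup, lies in finitely many cut-and-project sets
built on one random lattice of arithmetic type. In the plane the same holds
for every uniformly discrete $\ASL_2(\R)$-invariant random set. We also
characterize Meyer sets by non-escape of mass along a single orbit. The proofs
use additive combinatorics and Fourier analysis, and require no moment
assumptions.
\end{abstract}

\maketitle

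\section{Introduction}

Write $\R^n=\R^d\oplus\R^m$, and let $\piphys$ and $\piint$ be the projections
to the two summands. A \emph{grid} is a translate of a lattice. A grid
$\LL\subset\R^n$ and a \emph{window} $W\subset\R^m$ determine the
\emph{cut-and-project set}
\[
\Lambda(\LL,W)=\piphys\bigl(\LL\cap\piint^{-1}(W)\bigr).
\]
It is \emph{irreducible} if {\bf (D)} $\piint(\LL)$ is dense, {\bf (I)}
$\piphys$ is injective on $\LL$, and {\bf (Reg)} $W$ is a bounded Borel set with
nonempty interior and null boundary. We allow $m=0$. Let $\ALN_n$ be the space
of grids of covolume one, and $\Cl(\R^d)$ the space of closed subsets of $\R^d$
with the Chabauty--Fell topology. The group
$\ASL_d(\R)=\SL_d(\R)\ltimes\R^d$ acts on both spaces, on the first through the
summand $\R^d$.

Marklof and Str\"ombergsson \cite{MS} obtained invariant measures on
$\Cl(\R^d)$ from homogeneous measures on $\ALN_n$. R\"uhr, Smilansky and Weiss
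call an ergodic $\SL_d(\R)$-invariant probability measure an \emph{RMS measure}
if it is carried by irreducible cut-and-project sets. Their main theorem
\cite[Thm.~1.1]{RSW} says that every RMS measure comes from this construction,
and that the relevant group is obtained from $\SL_k$ or $\Sp_{2k}$ over a real
number field.

That theorem answers a special case of Marklof's question of describing all
invariant point processes (see \cite[\S1.3]{FM}). Fr\k{a}czyk and Machado
\cite{FM} treated the analogue for $\ASL_d(\Z)$-invariant subsets of $\Z^d$ when
$d\ge3$, using property (T) and superrigidity. Neither tool is available in the
plane. Our purpose is to \emph{deduce} the cut-and-project structure from
invariance and discreteness, by arguments that cover $d=2$.

\subsection{Classification without a cut-and-project hypothesis}
For $\Lambda\subset\R^d$ put
\[
\Delta=\Lambda-\Lambda,\qquad
\sep(\Lambda)=\inf\{|w|:w\in\Delta\sm\{0\}\},\qquad
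\Lambda_R=\Lambda\cap B_R,
\]
where $B_R$ is the closed ball of radius $R$ about $0$. The set $\Lambda$ is
\emph{uniformly discrete} if $\sep(\Lambda)>0$. It has \emph{finite local
complexity} if $\Delta$ meets every ball in a finite set, which is a stronger
condition. We do not require $\Lambda$ to be relatively dense.

Write $x=(x',x_d)\in\R^{d-1}\times\R$. For $t>0$ and $\theta\in\R^{d-1}$ let
\[
a_t(x)=\bigl(t^{1/(d-1)}x',\,t^{-1}x_d\bigr),\qquad
u_\theta(x)=(x'-x_d\theta,\,x_d).
\]
The products $a_tu_\theta$ form a solvable subgroup $Q\subset\SL_d(\R)$ of
dimension $d$. For $d=2$ it is the $ax+b$ group.

For a finite set $A$ let $r_A(w)=\#\{(a,b)\in A^2:b-a=w\}$. A measure $\mu$ on
$\Cl(\R^2)$ satisfies {\bf (Rep)} if for some $c>0$
\[
\limsup_{R\to\infty}\ \mu\bigl\{\Lambda:\ r_{\Lambda_R}(w)\geq cR^2
\text{ for some $w$ with } 0<|w|\leq 1/c\bigr\}>0.
\]
This asks only for one vector, which may depend on $\Lambda$ and $R$, that is
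repeated with positive frequency.

\begin{thm}\label{thm:main}
Let $\mu$ be a Borel probability measure on $\Cl(\R^d)$ which gives no mass to
$\varnothing$ or $\{0\}$, and is invariant and ergodic under a group $F$. Assume
one of the following.
\begin{itemize}
\item[(a)] $d\geq2$, $F$ is closed, $Q\subset F\subset\SL_d(\R)$, and almost
every set has finite local complexity.
\item[(b)] $d=2$, $F=\ASL_2(\R)$, and almost every set is uniformly discrete.
\item[(c)] $d=2$, $F=\SL_2(\R)$, almost every set is uniformly discrete, and
{\bf (Rep)} holds.
\end{itemize}
Then, after rescaling $\R^d$ by a constant, there are $m\geq0$, $J\geq1$, a
closed ball $W\subset\R^m$ about $0$, and an ergodic $F$-invariant probability
measure on $\Cl(\R^d)\times\ALN_n^J$, where $n=d+m$, which projects to $\mu$ and
has the following properties.
\begin{itemize}
\item[(i)] For almost every $(\Lambda,\LL_1,\dots,\LL_J)$, the grids $\LL_j$ are
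translates of one lattice $\LL$ satisfying {\bf (D)} and {\bf (I)}, we have
\begin{equation}\label{eq:cover}
\Lambda\subset\Lambda(\LL_1,W)\sqcup\dots\sqcup\Lambda(\LL_J,W),
\end{equation}
and $\Lambda$ meets each of these $J$ sets.
\item[(ii)] Almost surely, each of $\Lambda-\Lambda$ and $\Lambda(\LL,W)$ is
covered by finitely many translates of the other.
\item[(iii)] The law of $(\LL_1,\dots,\LL_J)$ is homogeneous and invariant under
all of $\SL_d(\R)$, and the law of each $\Lambda(\LL_j,W)$ is an RMS measure. The
law of $\LL$ is the invariant measure on a closed orbit of a conjugate of
$\Res_{\KK/\Q}(\mathbf G)_\R^\circ$. Here $\KK$ is a real number field, and
either $\mathbf G=\SL_k$, $k\geq d$, $n=k[\KK:\Q]$, or $\mathbf G=\Sp_{2k}$,
$d=2$, $n=2k[\KK:\Q]$.
\end{itemize}
\end{thm}

Case (a) weakens both hypotheses of \cite[Thm.~1.1]{RSW}, the one on the sets
and the one on the group. It includes cut-and-project sets with any locally
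compact abelian internal group and any relatively compact window. Every subset
of the right-hand side of \eqref{eq:cover} has finite local complexity, so this
hypothesis is necessary. So is {\bf (Rep)} in case (c); see \S\ref{subsec:rep}.
The list of groups in (iii) is taken from \cite{RSW}. What we supply is the
lattice to which it applies.

The inclusion \eqref{eq:cover} cannot be replaced by an equality, since
deleting points independently at random preserves the hypotheses. The measure
$\mu$ itself need not be $\SL_d(\R)$-invariant in case (a): intersect a random
lattice with the half-space $x_d>0$. The Poisson process shows that uniform
discreteness is needed in (b). For the group of Euclidean motions there is no
comparable rigidity, by the realization theorems of Bj\"orklund \cite{Bj}.

Case (b) gives a dichotomy with no discreteness hypothesis.

\begin{cor}\label{cor:dichotomy}
Let $\mu$ be an ergodic $\ASL_2(\R)$-invariant probability measure on the
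nonempty closed subsets of $\R^2$. Then either $\Lambda-\Lambda$ is almost
surely dense in $\R^2$, or the conclusion of Theorem \ref{thm:main} holds.
\end{cor}

Fr\k{a}czyk and Machado \cite[Conj.~1.5]{FM} ask whether every affine invariant
point process other than a Poisson process can be coupled invariantly with a
random cut-and-project set that it meets. Corollary \ref{cor:dichotomy} provides
such a coupling for all nonempty ergodic planar processes whose difference set
is not dense.

\subsection{A criterion for a single set}
A \emph{Meyer set} is a relatively dense set with uniformly discrete difference
set. Case (a) rests on a statement in which there is no invariant measure. Let
$\sigma$ be the rotation invariant probability measure on lines $\ell$ through
$0$ in $\R^d$. For $R,v>0$ put
\begin{gather*}
T_\ell(R,v)=\bigl\{x\in B_{2R}:\dist(x,\ell)\leq(v/R)^{1/(d-1)}\bigr\},\\
N_\Lambda(\ell,R,v)=\#\bigl((\Delta\sm\{0\})\cap T_\ell(R,v)\bigr).
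\end{gather*}
For large $R$ the tube $T_\ell(R,v)$ has volume comparable to $v$. Along a
sequence $R_i\to\infty$, consider the conditions
\begin{itemize}
\item[{\bf (N1)}] $\displaystyle\lim_{v\to0}\ \limsup_{i\to\infty}\
\sigma\{\ell:N_\Lambda(\ell,R_i,v)\geq1\}=0$;
\item[{\bf (N2)}] $\displaystyle\lim_{M\to\infty}\ \limsup_{i\to\infty}\
\sigma\{\ell:N_\Lambda(\ell,R_i,v)>M\}=0$ for every $v>0$.
\end{itemize}
If $g\in\SL_d(\R)$ makes the tube round, then $N_\Lambda$ counts short
differences of $g\Lambda$. So these conditions say that expanding spheres in the
orbit of $\Lambda$ lose no mass, either by collision of points or by growth of
local complexity.

\begin{thm}\label{thm:single}
Let $d\geq2$, let $\Lambda\subset\R^d$ be uniformly discrete, and let
$R_i\to\infty$ satisfy $\inf_i R_i^{-d}\,\#\Lambda_{R_i}>0$. Then
$\Lambda-\Lambda$ is a Meyer set if and only if {\bf (N1)} and {\bf (N2)} hold.
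\end{thm}

The closest earlier criteria require $\Lambda-\Lambda$ to have finite density;
see Lev and Olevskii \cite[Lemma~8]{LO}, and Konieczny \cite{Ko}, who approached
the question through additive combinatorics. In Theorem \ref{thm:single} the
exceptional tubes may a priori contain any number of differences. This is why
Theorem \ref{thm:main} needs no integrability assumption.

\subsection{Method, and what is left open}
In \S\ref{sec:energy} we show that {\bf (N1)} and large additive energy force
the whole difference set to be a Meyer set. The proof separates high and low
frequencies, in the spirit of Guth, Solomon and Wang \cite{GSW}. Large energy is
established in \S\ref{sec:solvable} and \S\ref{sec:plane}. In case (b) this uses
a shearing argument of the kind introduced by Ratner, and a theorem of Elekes
on rich lines. The lattice is constructed in \S\ref{sec:lattice}.

I expect that {\bf (Rep)} is automatic in case (c), as it is in case (b), but I
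have not proved this. Nor does this paper classify the invariant subsets of the
right-hand side of \eqref{eq:cover}.

\section{Basics}

We write $X\ll Y$ for $X\leq CY$, and both $\#A$ and $|A|$ for the cardinality
of a set. For $k\in\N$, $kA$ is the $k$-fold sumset of $A$. We will use the
following fact repeatedly: on a probability space,
\begin{equation}\label{eq:first}
0\leq f\leq1\ \text{ and }\int f\geq p
\quad\Longrightarrow\quad
\{f\geq p/2\}\text{ has measure at least }p/2.
\end{equation}

\subsection{Meyer sets}
Call $\Lambda$ \emph{tame} if $\Lambda-\Lambda$ is a Meyer set and $\Lambda$ has
positive upper density, that is, $\limsup R^{-d}\,\#\Lambda_R>0$. Tameness is
preserved by $\ASL_d(\R)$. The next lemma is standard.

\begin{lem}\label{lem:syndetic}
If $\Lambda$ is uniformly discrete and has positive upper density, then
$\Delta$ is relatively dense.
\end{lem}

\begin{proof}
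Otherwise there are arbitrarily large balls missing $\Delta$. Among their
centers we can choose inductively $t_1,t_2,\dots$ with
$\dist(t_i-t_j,\Delta)\geq\sep(\Lambda)$ for $i\ne j$. Then
$\bigcup_{i\leq k}(\Lambda+t_i)$ is $\sep(\Lambda)$-separated, and its upper
density is $k$ times that of $\Lambda$. This is impossible for large $k$.
\end{proof}

\begin{thm}[Meyer \cite{Me}, Lagarias {\cite[Thm.~3.1]{La}}]\label{thm:lagarias}
Let $X\subset\R^d$ be a Meyer set. The group $L$ generated by $X$ is finitely
generated, and there is a linear map $\alpha:\R^d\to L\otimes_\Z\R$ such that
$w\otimes1-\alpha(w)$ is bounded for $w\in X$.
\end{thm}

\subsection{Additive combinatorics}
The \emph{additive energy} of a finite set $X$ is $E(X)=\sum_w r_X(w)^2$. It is
at most $|X|^3$. The Balog--Szemer\'edi--Gowers theorem and the
Pl\"unnecke--Ruzsa inequalities \cite[\S2.5, \S6.5]{TV} give the following.

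\begin{thm}\label{thm:bsg}
If $E(X)\geq c|X|^3$, then there is $A\subset X$ with $|A|\gg_c|X|$ and
$|kA-lA|\ll_{c,k,l}|A|$ for all $k,l\geq0$.
\end{thm}

\begin{thm}[Elekes \cite{El}; in this form {\cite[Thm.~2.3]{PRRW}}]
\label{thm:elekes}
Let $c>0$, let $N$ be large in terms of $c$, and let $X\subset\R$ have $N$
elements. Suppose that each of at least $cN$ lines, none horizontal or
vertical, contains at least $cN$ points of $X\times X$. Then $\gg_cN$ of the
lines are parallel, or $\gg_cN$ of them pass through one point.
\end{thm}

A \emph{homothety} of ratio $\lambda\neq0$ is a map $h(z)=a+\lambda z$.

\begin{cor}\label{cor:elekes}
Let $A,B\subset\R^2$ have at most $N$ elements each, with $N$ large in terms of
$c$. Suppose that at least $cN$ homotheties $h$ satisfy $|h(B)\cap A|\geq cN$.
Then either $\gg_cN$ of them have the same ratio, or there are $p,q\in\R^2$ such
that $\gg_cN$ of them satisfy $h(p)=q$.
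\end{cor}

\begin{proof}
Write the homotheties as $h_i(z)=a_i+\lambda_iz$. Choose a linear functional
$\pi$ which is injective on $A\cup B\cup\{a_i\}$ and vanishes on none of the
nonzero vectors
\[
(\lambda_j-\lambda_i)(a_k-a_i)-(\lambda_k-\lambda_i)(a_j-a_i).
\]
Apply Theorem \ref{thm:elekes} to $\pi(A\cup B)$ and the lines
$y=\pi(a_i)+\lambda_ix$. Parallel lines have equal $\lambda_i$. For a family of
concurrent lines, the $\lambda_i$ are distinct and the points
$(\lambda_i,\pi(a_i))$ are collinear. By the choice of $\pi$ the points
$(\lambda_i,a_i)$ are then collinear, that is, $a_i=q-\lambda_ip$ for some
$p,q$.
\end{proof}

\subsection{Homogeneous dynamics}
An ergodic probability preserving action of $\ASL_2(\R)$ is ergodic under
$\SL_2(\R)$ by the Mautner phenomenon, and then under every $u_t$, $t\neq0$, by
Moore's theorem \cite[Ch.~2]{Zi}.

By theorems of Ratner \cite{Ra} and Shah \cite[Thm.~1.4]{Sh}, every ergodic
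$\SL_d(\R)$-invariant probability measure on $\ALN_n^J$ is homogeneous, and for
every $y\in\ALN_n^J$ the measures
$\int_{[0,1]^{d-1}}\delta_{a_tu_\theta y}\,d\theta$ converge as $t\to\infty$ to
an $\SL_d(\R)$-invariant probability measure. Integrating over $y$ shows that a
$Q$-invariant probability measure is $\SL_d(\R)$-invariant. We record the
consequence.

\begin{thm}\label{thm:ratner}
Let $F$ be as in Theorem \ref{thm:main}. An ergodic $F$-invariant probability
measure on $\ALN_n^J$ is invariant and ergodic under $\SL_d(\R)$, and is
homogeneous.
\end{thm}

\begin{thm}[{\cite[Thm.~3.1]{RSW}}]\label{thm:rsw}
Consider an ergodic $\SL_d(\R)$-invariant probability measure on lattices of
covolume one in $\R^n$, for which almost every lattice satisfies {\bf (D)} and
{\bf (I)}. It is the invariant measure on a closed orbit of a conjugate of
$\Res_{\KK/\Q}(\mathbf G)^\circ_\R$, with $\KK$ and $\mathbf G$ as in Theorem
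\ref{thm:main}(iii).
\end{thm}

\section{From additive energy to Meyer sets}\label{sec:energy}

\subsection{The main estimate}
Large energy says that a positive proportion of a set is structured. The next
proposition shows that, under {\bf (N1)}, all of it is.

\begin{prop}\label{prop:energy}
Let $\Lambda\subset\R^d$, $d\geq2$, be uniformly discrete. Suppose that
{\bf (N1)} holds along $R_i\to\infty$, and that $E(\Lambda_{R_i})\geq cR_i^{3d}$
for some $c>0$. Then $\Lambda$ is tame.
\end{prop}

\begin{proof}
Put $r_0=\sep(\Lambda)$. Let $v>0$ be a parameter, let $R=R_i$ be large in terms
of $v$, and put $s=(v/R)^{1/(d-1)}$, so that $s<\min(r_0,1)$. In Steps 1--3,
implicit constants depend only on $d$, $c$ and $r_0$. For a finite set $S$, let
$\delta_S$ be its counting measure.

\medskip
\textbf{Step 1: A majorant.}
We have $R^d\ll|\Lambda_R|\ll R^d$. Let $A\subset\Lambda_R$ be given by Theorem
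\ref{thm:bsg}. If $S\subset A+A$ has diameter less than $r_0$, then
$|S||A|=|S+A|\leq|3A|\ll|A|$. So $A+A$ has $O(1)$ points in every unit ball.

Choose a maximal set $P\subset\Lambda_R$ such that the sets $A-p$, $p\in P$, are
at distance greater than $s$ from each other. Then $A-P$ is an $s$-separated set
of $|A||P|$ points, and by maximality
\begin{equation}\label{eq:maximal}
\Lambda_R\subset P+A-A+B_s.
\end{equation}
Our aim is to bound $|P|$. Define
\[
\nu=\frac{1}{|A||P|}\,\delta_{A+A}*\delta_{-A}*\delta_{-P}.
\]
This is an average of translates of $\delta_{A+A}$, so it gives mass $O(1)$ to
every unit ball. Since $\delta_{A+A}*\delta_{-A}\geq|A|\delta_A$, we also have
\begin{equation}\label{eq:majorant}
\nu\geq|P|^{-1}\delta_{A-P}.
\end{equation}

\medskip
\textbf{Step 2: The Fourier transform of the majorant.}
If a finite set $S$ has $O(1)$ points in every ball of radius $1/T$, then
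\begin{equation}\label{eq:sieve}
\int_{B_T}|\widehat{\delta_S}|^2\ll T^d|S|.
\end{equation}
Indeed, take a smooth $\psi$ supported in $B_1$ with
$\widehat\psi\geq\mathbf 1_{B_1}$. The integral is at most
$T^d\sum_{a,b\in S}\psi(T(a-b))$.

Let $1\leq T\leq1/s$. We may use \eqref{eq:sieve} for $A$ and $A+A$ at radius
$T$, and for $A-P$ at radius $1/s$. Note that
$|\widehat{\delta_A}||\widehat{\delta_P}|$ equals $|\widehat{\delta_{A-P}}|$ and
is at most $|P||\widehat{\delta_A}|$. The Cauchy--Schwarz inequality gives
\[
\int_{B_T}|\widehat\nu|\ll
\min\bigl\{T^d,\ (T/s)^{d/2}|P|^{-1/2}\bigr\}
\leq T^{3d/4}s^{-d/4}|P|^{-1/4}.
\]
Since $3d/4>1$, summing over dyadic shells yields
\begin{equation}\label{eq:high}
\int_{1\leq|\xi|\leq1/s}\frac{|\widehat\nu(\xi)|}{|\xi|}\,d\xi
\ll s^{1-d}|P|^{-1/4}.
\end{equation}

\medskip
\textbf{Step 3: Counting in tubes.}
Fix a Schwartz function $\phi\geq\mathbf 1_{B_3}$ with $\widehat\phi$ supported
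in $B_1$. Let $x^\parallel$ and $x^\perp$ be the components of $x$ along $\ell$
and orthogonal to it, and put $\phi_\ell(x)=\phi(x^\parallel/R+x^\perp/s)$. Then
$\phi_\ell\geq1$ on $T_\ell(R,v)$, and $\int\phi_\ell\ll Rs^{d-1}=v$. The
function $\widehat{\phi_\ell}$ is $O(v)$, and it vanishes unless
$|\xi|\leq1/s$ and $|\xi^\parallel|\leq1/R$. Hence
\begin{equation}\label{eq:average}
\int|\widehat{\phi_\ell}(\xi)|\,d\sigma(\ell)\ll\frac{v}{R|\xi|}
=\frac{s^{d-1}}{|\xi|}.
\end{equation}
Fix a Schwartz function $\chi$ with $\mathbf 1_{B_1}\leq\widehat\chi\leq1$. The
function $\nu*\chi$ is $O(1)$. Splitting $\nu$ into $\nu*\chi$ and the
remainder, we get
\[
\int\phi_\ell\,d\nu\leq C_1v+e(\ell),\qquad
e(\ell)=\int_{1\leq|\xi|\leq1/s}|\widehat{\phi_\ell}||\widehat\nu|.
\]
By \eqref{eq:high} and \eqref{eq:average}, $\int e\,d\sigma\leq C_2|P|^{-1/4}$.

Now let
\[
\Phi(\ell)=|P|^{-1}\,\#\{(a,p)\in A\times P:\ 0\neq a-p\in T_\ell(R,v)\}.
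\]
By \eqref{eq:majorant}, $\Phi(\ell)\leq\int\phi_\ell\,d\nu$. A given vector of
$B_{2R}$ lies in $T_\ell(R,v)$ for a set of $\ell$ of measure
$\gg(s/R)^{d-1}=vR^{-d}$. As $|A|\gg R^d$, this gives
$\int\Phi\,d\sigma\geq c_1v$. Finally $A-P\subset\Delta$, so $\Phi$ vanishes
outside the set $\{\ell:N_\Lambda(\ell,R,v)\geq1\}$. If $\beta$ is the measure
of this set, then
\[
c_1v\leq C_1v\beta+C_2|P|^{-1/4}.
\]
The constants do not depend on $v$. By {\bf (N1)} we can fix $v$ so that
$\beta\leq c_1/(2C_1)$ for all large $i$. Then $|P|\leq(2C_2/c_1v)^4$, a bound
independent of $i$.

\medskip
\textbf{Step 4: Letting $R$ tend to infinity.}
Fix $k$, and let $X\subset k\Lambda-k\Lambda$ be a finite set of diameter less
than $r_0/2$. For large $i$ we have $X\subset k\Lambda_R-k\Lambda_R$. The set
$A+X$ has $|A||X|$ points, at mutual distances at least $\min(r_0/2,\sep(X))$.
By \eqref{eq:maximal}, each of them is within $2ks$ of
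\[
A+2k(A-A)+kP-kP.
\]
This set has at most $C_k|A|$ elements, with $C_k$ independent of $i$ and $X$.
Since $s\to0$ as $i\to\infty$, we obtain $|X|\leq C_k$.

So $k\Lambda-k\Lambda$ is locally finite for every $k$. The case $k=4$ shows
that $\Delta-\Delta$ is uniformly discrete. By Lemma \ref{lem:syndetic},
$\Delta$ is relatively dense.
\end{proof}

\subsection{Popular differences}
For $w\neq0$ we have
\begin{equation}\label{eq:cap}
\sigma\{\ell:w\in T_\ell(R,v)\}\ll_d\frac{v}{R|w|^{d-1}}.
\end{equation}

\begin{lem}\label{lem:popular}
Let $\sep(\Lambda)\geq r_0$ and $R\geq1$, and let
$S=\{w\neq0:r_{\Lambda_R}(w)\geq cR^d\}$. Suppose that $S$ meets $T_\ell(R,v)$
for a set of $\ell$ of measure at least $c$. Then $E(\Lambda_R)\gg R^{3d}$, with
a constant depending only on $d,r_0,c,v$.
\end{lem}

\begin{proof}
Each point of $\Lambda$ has $O(\rho^d)$ other points within distance $\rho$.
Therefore $\sum_{0<|w|\leq\rho}r_{\Lambda_R}(w)\ll\rho^dR^d$, and
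$|S\cap B_\rho|\ll\rho^d$ for all $\rho>0$. By \eqref{eq:cap}, for every
$\varepsilon>0$,
\[
1\ll\sum_{w\in S}\frac1{R|w|^{d-1}}
\ll\varepsilon+\frac{|S|}{\varepsilon^{d-1}R^d},
\]
where the first term accounts for $|w|\leq\varepsilon R$. Taking $\varepsilon$
small gives $|S|\gg R^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:single}]
If $\Delta$ is a Meyer set, it is uniformly discrete. Summing \eqref{eq:cap}
over $\Delta\cap B_{2R}$ gives $\int N_\Lambda(\ell,R,v)\,d\sigma\ll_\Lambda v$,
and both conditions follow from Markov's inequality.

For the converse let $R=R_i$. The projection of $B_R$ to $\ell^\perp$ can be cut
into $O(1+R^d/v)$ cells of diameter at most $(v/R)^{1/(d-1)}$. Fix $v$ so large
that, for large $i$, there are at most $|\Lambda_R|/2$ cells. Then at least half
of the points of $\Lambda_R$ project to the same cell as another point. So for
every $\ell$,
\[
\sum_{0\neq w\in T_\ell(R,v)}r_{\Lambda_R}(w)\geq|\Lambda_R|/2.
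\]
By {\bf (N2)} there is $M$ such that, for large $i$ and a set of $\ell$ of
measure at least $1/2$, this sum has at most $M$ nonzero terms. One of them is
then at least $|\Lambda_R|/2M$. Apply Lemma \ref{lem:popular} and Proposition
\ref{prop:energy}.
\end{proof}

\section{Measures invariant under a solvable group}\label{sec:solvable}

In this section $\mu$ is a $Q$-invariant probability measure on uniformly
discrete subsets of $\R^d$, with no mass on $\varnothing$ or $\{0\}$.

\begin{lem}\label{lem:density}
There are $c,p>0$ such that $\mu\{\#\Lambda_R\geq cR^d\}\geq p$ for all large
$R$.
\end{lem}

\begin{proof}
On the hyperplane $x_d=0$ the maps $a_t$ are dilations. If $\Lambda$ were almost
surely contained in it, the length of a shortest nonzero vector of $\Lambda$
would have a dilation invariant law on $(0,\infty)$, which is impossible. So for
some $r$, the set $\Lambda$ meets
\[
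\Omega=\{x:|x'|\leq r,\ 1/r\leq|x_d|\leq r\}
\]
with positive probability, say $2p$. By invariance and \eqref{eq:first}, with
probability at least $p$ the set of $\theta\in[0,1]^{d-1}$ for which
$a_tu_\theta\Lambda$ meets $\Omega$ has measure at least $p$.

If $t\geq1$ and $a_tu_\theta x\in\Omega$, then $|x|\leq Ct$ with $C=C(d,r)$, and
$\theta$ is within $r^2t^{-d/(d-1)}$ of $x'/x_d$. Each point of $\Lambda$ thus
accounts for a set of $\theta$ of measure $O(t^{-d})$. Hence
$\#\Lambda_{Ct}\gg t^d$ on the above event.
\end{proof}

\begin{lem}\label{lem:select}
Let $R_i\to\infty$, and let $\mathcal E_i$ be Borel sets with
$\mu(\mathcal E_i)\geq p>0$. For $\Lambda$ in a set of positive measure, there
is a subsequence along which $\Lambda\in\mathcal E_i$ and {\bf (N1)} holds. If
almost every set has finite local complexity, we may also require {\bf (N2)}.
\end{lem}

\begin{proof}
Almost every line has the form $\ell=\R(\theta,1)$. For $x\in T_\ell(R,v)$ we
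have $|x_d|\leq2R$ and $|x'-x_d\theta|\leq(1+|\theta|)(v/R)^{1/(d-1)}$. With
$t=Rv^{-1/d}$ it follows that
\[
a_tu_\theta T_\ell(R,v)\subset B_\rho,\qquad\rho=(3+|\theta|)v^{1/d}.
\]
By invariance, for all $R$ and $M\ge0$,
\[
\mu\{N_\Lambda(\ell,R,v)>M\}\leq
\mu\bigl\{\#\bigl((\Delta\sm\{0\})\cap B_\rho\bigr)>M\bigr\}.
\]
The right-hand side does not involve $R$. For $M=0$ it tends to $0$ as $v\to0$.
Under finite local complexity it also tends to $0$ as $M\to\infty$ with $v$
fixed. By dominated convergence in $\ell$, there are $v_j>0$ and $M_j$ such that
for all $j\geq1$ and all $R$,
\[
(\mu\times\sigma)\bigl\{N_\Lambda(\ell,R,v_j)\geq1\ \text{ or }\
N_\Lambda(\ell,R,j)>M_j\bigr\}\leq 4^{-j}p/2.
\]
Here we take $M_j=\infty$ if finite local complexity is not assumed.

By Markov's inequality, there is $\mathcal E_i'\subset\mathcal E_i$ of measure at
least $p/2$ on which, for $R=R_i$ and every $j$, the displayed condition holds
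for a set of $\ell$ of measure at most $2^{-j}$. The set of $\Lambda$ lying in
infinitely many $\mathcal E_i'$ has measure at least $p/2$, and has the required
property.
\end{proof}

\begin{prop}\label{prop:a}
In case (a) of Theorem \ref{thm:main}, almost every set is tame.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:select} to the events of Lemma \ref{lem:density}. By
Theorem \ref{thm:single} the tame sets have positive measure, and by ergodicity
they have full measure.
\end{proof}

\section{Uniformly discrete sets in the plane}\label{sec:plane}

Here $d=2$, so that $a_t(x,y)=(tx,y/t)$ and $u_t(x,y)=(x-ty,y)$. We write
$U=\{u_t\}$ and $e_1=(1,0)$, $e_2=(0,1)$.

\subsection{One repeated vector suffices}\label{subsec:rep}

\begin{prop}\label{prop:c}
In case (c) of Theorem \ref{thm:main}, almost every set is tame.
\end{prop}

\begin{proof}
By {\bf (Rep)} there are $c,C,r_0>0$ and a sequence of $T\to\infty$ such that,
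with probability $\gg1$, we have $\sep(\Lambda)\geq r_0$ and
$r_{\Lambda_T}(w)\geq cT^2$ for some $0<|w|\leq C$. Implicit constants below are
independent of $T$.

For such $\Lambda$ and $w$ let $X=\{a\in\Lambda_T:a+w\in\Lambda\}$. Put
$S=[-1,1]\times[-T,T]$. A random rotation $k$ sends a given point of $B_T$ into
$S$ with probability $\gg1/T$, and always $|kX\cap S|\ll T$. By
\eqref{eq:first}, $|kX\cap S|\gg T$ for a set of $k$ of measure $\gg1$. Since
$\mu$ is rotation invariant, the following has probability $\gg1$: there is $w$
with $0<|w|\leq C$, and there are $\gg T$ points $a\in\Lambda\cap S$ with
$a+w\in\Lambda$.

Put $R=(C+2)\sqrt T$ and $v=C(C+2)$. The map $a_{\sqrt T}$ sends $S+B_C$ into
$B_R$, and sends $B_C$ into $T_{\R e_1}(R,v)$. By invariance under this map and
under rotations, for every $\ell$ we have
\[
\mu\bigl\{r_{\Lambda_R}(w)\geq c_1R^2\text{ for some }
0\neq w\in T_\ell(R,v)\bigr\}\geq c_1,
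\]
with $c_1>0$ independent of $T$ and $\ell$. By Fubini's theorem and
\eqref{eq:first}, with probability at least $c_1/2$ this event occurs for a set
of $\ell$ of measure at least $c_1/2$. Choose $r_1>0$ with
$\mu\{\sep<r_1\}<c_1/4$. Lemma \ref{lem:popular} gives $E(\Lambda_R)\gg R^6$
with probability at least $c_1/4$. We conclude by Lemma \ref{lem:select},
Proposition \ref{prop:energy} and ergodicity.
\end{proof}

Conversely, \eqref{eq:cover} implies {\bf (Rep)}. On the event of Lemma
\ref{lem:density}, half of the points of $\Lambda_R$ have a neighbor in
$\Lambda_R$ within a fixed distance $C$. By finite local complexity, there is
$M$ with $\#(\Delta\cap B_C)\leq M$ outside an event of probability $p/2$. One
of these at most $M$ vectors is then repeated $\gg R^2$ times.

\subsection{Palm measures of pairs}
In this subsection and the next, $\mu$ is as in case (b). We will prove that it
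satisfies {\bf (Rep)}.

\begin{lem}\label{lem:palm}
There is a finite $U$-invariant measure $\nu$, carried by sets containing $0$
and $e_1$, with the following property. A $U$-invariant Borel set $\mathcal N$
is $\nu$-null if and only if, for $\mu$-a.e.\ $\Lambda$, we have
$g\Lambda\notin\mathcal N$ for all $g\in\ASL_2(\R)$ with $0,e_1\in g\Lambda$.
\end{lem}

\begin{proof}
The point is to show that pairs have finite intensity. Let $\mu_\Lambda$ be the
ergodic components of $\mu$ for the translation action. For Borel
$\Omega\subset\R^2\sm\{0\}$ put
\[
\gamma_\Lambda(\Omega)=\int\#\bigl\{(a,b)\in\Lambda'\times\Lambda':
a\in[0,1)^2,\ b-a\in\Omega\bigr\}\,d\mu_\Lambda(\Lambda').
\]
For $g\in\SL_2(\R)$ we have $\gamma_{g\Lambda}=g_*\gamma_\Lambda$ almost
everywhere. Since $\sep$ is translation invariant, there is $C(\Lambda)<\infty$
with $\gamma_\Lambda(B_R)\leq C(\Lambda)R^2$ for $R\geq1$.

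Take $\Omega=\{(x,y):1\leq y\leq2,\ 0\leq x<y\}$ and
$f(\Lambda)=\min(\gamma_\Lambda(\Omega),M)$. The sets
$a_{1/\sqrt k}u_{-j}\Omega$, $0\leq j<k$, are disjoint and lie in
$B_{3\sqrt k}$. Therefore
\[
\frac1k\sum_{j=0}^{k-1}f\bigl(u_ja_{\sqrt k}\Lambda\bigr)\leq9C(\Lambda).
\]
As $u_1$ is ergodic and $a_{\sqrt k}$ preserves $\mu$, the left-hand side
converges in probability to $\int f\,d\mu$. So
$\int f\,d\mu\leq9\operatorname{ess\,inf}C$. Letting $M\to\infty$ gives
$\int\gamma_\Lambda(\Omega)\,d\mu<\infty$.

The measure $\int\sum_{a\neq b\in\Lambda}\delta_{(\Lambda,a,b)}\,d\mu(\Lambda)$
is $\ASL_2(\R)$-invariant, and this group is transitive on pairs $a\neq b$. By
the bound just proved, the projection of the measure to pairs is a finite
multiple of $da\,db$. Disintegrate it as $\int\nu_{a,b}\,da\,db$. By uniqueness
of disintegration and \cite[Prop.~B.5]{Zi}, the finite measures $\nu_{a,b}$ can
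be chosen with $g_*\nu_{a,b}=\nu_{ga,gb}$ for all $g,a,b$. The stabilizer of
$(0,e_1)$ is $U$, so $\nu=\nu_{0,e_1}$ is as required.
\end{proof}

In particular, an $\ASL_2(\R)$-invariant property which holds $\mu$-a.e.\ also
holds $\nu$-a.e. We will use two consequences of Birkhoff's theorem for a flow
preserving a finite measure. Almost every point of a measurable set returns to
it with a positive limiting frequency, in both time directions. Since the
limits exist,
\begin{equation}\label{eq:gaps}
\text{subintervals of $[-T,T]$ containing no return time have length $o(T)$.}
\end{equation}

Let $\mathcal D(\Lambda)$ be the set of lines spanned by nonzero vectors of
$\Delta$.

\begin{lem}\label{lem:isolated}
For $\mu$-a.e.\ $\Lambda$, every $\ell\in\mathcal D(\Lambda)$ and every $C$, the
set $(\Delta\cap B_C)\sm\ell$ is at positive distance from $\ell$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:palm} it suffices to treat $\ell=\R e_1$ and $\nu$-a.e.\
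$\Lambda$. Choose a rational $0<r\leq\sep(\Lambda)$. We may assume
\eqref{eq:gaps} for the returns of $u_t\Lambda$ to $\{\sep\geq r\}$. Suppose
$(x,y)\in\Delta\cap B_C$ and $0<|y|<r/2$. Then $|u_t(x,y)|<r$ whenever
$|x-ty|\leq r/2$. These $t$ form an interval of length $r/|y|$ inside $[-T,T]$,
where $T=(C+r)/|y|$. By \eqref{eq:gaps}, $|y|$ is bounded below.
\end{proof}

Define the \emph{slope} of $(x,y)$, $y\neq0$, to be $x/y$. Let $\Sigma$ be the
set of slopes of vectors of $\Delta$. For $\tau\in\Sigma$, let $\hgt(\tau)$ be
the infimum of $|y|$ over $(x,y)\in\Delta$ of slope $\tau$. For $k\in\N$ put
\[
\Sigma_k=\bigl\{\tau\in\Sigma:\ \hgt(\tau')>\hgt(\tau)\text{ for all }
\tau'\in\Sigma\text{ with }0<|\tau'-\tau|<1/k\bigr\}.
\]
These sets increase with $k$, and $\Sigma_k$ is $1/k$-separated. If $\Lambda$
satisfies Lemma \ref{lem:isolated}, then $\Sigma=\bigcup_k\Sigma_k$. Indeed, if
$\tau$ lay in no $\Sigma_k$, then $\Delta$ would contain a bounded sequence of
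vectors with slopes different from $\tau$ and tending to $\tau$.

An \emph{edge} of $\Lambda$ is a pair $e=(a,a+\lambda e_1)$ of its points, and
$\lambda>0$ is its \emph{length}. Let $Z_k(e)$ be the set of $b\in\Lambda$ such
that
\begin{itemize}
\item the second coordinate of $b-a$ has absolute value in $[1/k,k]$, and
\item the slopes of $b-a$ and $b-a-\lambda e_1$ belong to $\Sigma_k$.
\end{itemize}
Call $e$ \emph{$k$-good} if $1/k\leq\lambda\leq k$ and
$\#\bigl(Z_k(e)\cap(a+B_T)\bigr)\geq T/k$ for all $T\geq k$.

\begin{lem}\label{lem:good}
For $\mu$-a.e.\ $\Lambda$ and every $g\in\SL_2(\R)$, each edge of $g\Lambda$ is
$k$-good for some $k$.
\end{lem}

\begin{proof}
An edge is $k$-good for some $k$ exactly when
$\liminf_T\#(Z_k(e)\cap B_T)/T>0$ for some $k$. This property is preserved by
translations, by $U$ and by the maps $a_t$. By Lemma \ref{lem:palm} it suffices
to prove it for $e=(0,e_1)$ and $\nu$-a.e.\ $\Lambda$.

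A nonempty translation invariant random set almost surely does not lie in a
line. Since $\Sigma=\bigcup\Sigma_k$, it follows that $Z_k(e)\cap B_k$ is
nonempty for some $k$. The map $u_t$ fixes $e$, translates all slopes by $-t$,
and preserves second coordinates. So the set $Z_k(e)$ of $u_t\Lambda$ is the
image under $u_t$ of that of $\Lambda$. By Birkhoff's theorem, $u_tZ_k(e)$ meets
$B_k$ for a set of $t\geq0$ of positive density. One point of $Z_k(e)$ accounts
for a time interval of length at most $2k^2$, and a point which accounts for a
time in $[0,T]$ lies in $B_{k+kT}$. This gives linear growth.
\end{proof}

\subsection{Finding a repeated vector}
Lemma \ref{lem:isolated} controls the directions of differences. It remains to
rule out that their lengths have a continuous distribution.

\begin{lem}\label{lem:length}
Let $\mu_0$ be a translation invariant ergodic probability measure on uniformly
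discrete sets which satisfy the conclusions of Lemmas \ref{lem:isolated} and
\ref{lem:good} and have an edge. Then there is a measurable function
$\lambda_1>0$, defined on a set of positive measure and invariant under
horizontal translations, such that $\lambda_1(\Lambda)e_1\in\Delta$.
\end{lem}

\begin{proof}
Choose $k$ so that, with positive probability, there is a $k$-good edge starting
in $\R\times[-k,k]$. Let $\mathcal G_T$ be the set of $k$-good edges starting in
$[0,T)\times[-k,k]$, and put
\[
\omega_{\Lambda,T}=\frac1T\sum_{e\in\mathcal G_T}\delta_{\lambda(e)},
\]
where $\lambda(e)$ is the length of $e$. Let $\mathcal I_1$ be the
$\sigma$-algebra of sets invariant under horizontal translations. The function
$\sep$ is almost surely constant, so $\#\mathcal G_1$ is bounded. By Birkhoff's
theorem, $\omega_{\Lambda,T}$ almost surely converges weakly to the conditional
expectation $\omega_\Lambda$ of $\omega_{\Lambda,1}$ given $\mathcal I_1$. This
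is a finite measure on $[1/k,k]$, and it is nonzero with positive probability.

Fix $\Lambda$ for which the convergence holds and $\omega_\Lambda\neq0$. We
claim that $\omega_\Lambda$ has an atom. Let $T$ be large; implicit constants
may depend on $\Lambda$ and $k$. Put
\begin{align*}
A&=\Lambda\cap\bigl([-T,2T]\times[-2k,2k]\bigr),\\
B&=\Bigl\{(x,y):\ |y|\geq k^{-2},\ \ \frac xy,\ \frac{x-1}y\in\Sigma_k,\ \
\Bigl|\frac xy\Bigr|\leq kT\Bigr\}.
\end{align*}
Then $|A|\ll T$. A point of $B$ is determined by its two slopes, and these
differ by at most $k^2$. Since $\Sigma_k$ is $1/k$-separated, $|B|\ll T$.

To $e=(a,a+\lambda e_1)\in\mathcal G_T$ attach the homothety
$h_e(z)=a+\lambda z$. The set $Z_k(e)\cap(a+B_T)$ is contained in
$h_e(B)\cap A$, so $|h_e(B)\cap A|\geq T/k$. As $\#\mathcal G_T\gg T$, Corollary
\ref{cor:elekes} applies.

Suppose that its second alternative holds. Then $\gg T$ edges satisfy
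$h_e(z)=q+\lambda(e)(z-p)$, and their lengths are distinct. Choose
$z_0\in\{0,e_1\}$ different from $p$. Then $h_e(z_0)\in A$ for all these edges.
By averaging over $B$, there is also $z_1\in B\sm\{p\}$ with $h_e(z_1)\in A$ for
$\gg T$ of them. So each of the lines $q+\R(z_i-p)$, $i=0,1$, contains $\gg T$
points of $A$.

On such a line, two consecutive points of $A$ have a difference $(x,y)$ with
$|x|\ll1$ and $|y|\ll1/T$. Since $\R e_1\in\mathcal D(\Lambda)$, Lemma
\ref{lem:isolated} forces $y=0$ when $T$ is large. Thus both $z_0-p$ and $z_1-p$
are horizontal. This puts $z_1$ on the horizontal axis, contrary to the
definition of $B$.

Hence $\gg T$ edges of $\mathcal G_T$ have the same length. So
$\omega_{\Lambda,T}$ has an atom of mass $\gg1$ for all large $T$, and its weak
limit has an atom, as claimed.

Let $\lambda_1(\Lambda)$ be the smallest of the atoms of $\omega_\Lambda$ of
maximal mass. This function is $\mathcal I_1$-measurable, and so is the event
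$\{\lambda_1e_1\notin\Delta\}$. On this event
$\omega_{\Lambda,1}(\{\lambda_1\})=0$, and therefore
$\omega_\Lambda(\{\lambda_1\})=0$ almost surely. So the event is null.
\end{proof}

\begin{prop}\label{prop:b}
In case (b) of Theorem \ref{thm:main}, {\bf (Rep)} holds, and almost every set
is tame.
\end{prop}

\begin{proof}
Let $\mu_0$ be a typical ergodic component of $\mu$ for the translation action.
The closed set $\overline\Delta$ does not change when $\Lambda$ is translated,
so it is $\mu_0$-almost surely constant. By Lemma \ref{lem:isolated}, a line
$\ell$ belongs to $\mathcal D(\Lambda)$ if and only if some open set meets
$\overline\Delta$ in a nonempty subset of $\ell\sm\{0\}$. So the countable set
$\mathcal D(\Lambda)$ is also almost surely constant. It has at least two
elements. After applying an element of $\SL_2(\R)$ to $\mu_0$, we may assume
that it contains both coordinate axes. Let $\mathbb F$ be the countable field
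generated by the now constant set $\Sigma$.

Lemma \ref{lem:length} gives a function $\lambda_1$. Applied after a quarter
turn, it gives a function $\lambda_2>0$, defined on a set of positive measure
and invariant under vertical translations, with $\lambda_2e_2\in\Delta$. The
$\sigma$-algebras of horizontally and of vertically invariant sets are
independent. Indeed, the two conditional expectations commute, and by
ergodicity their product is the projection to the constants. So $\lambda_1$ and
$\lambda_2$ are both defined with positive probability, and are independent
given this event.

Let $(a,a+\lambda_1e_1)$ be an edge, let $b\in\Lambda$, and write
$(b-a)/\lambda_1=(x,y)$. If $y\neq0$, then $1/y=x/y-(x-1)/y\in\mathbb F$. So all
second coordinates of $\Lambda-a$ lie in $\lambda_1\mathbb F$. In particular,
\[
\lambda_2/\lambda_1\in\mathbb F.
\]
Since $\mathbb F$ is countable, independence and Fubini's theorem show that the
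law of $\lambda_1$ has an atom.

Thus there is a fixed $w\neq0$ with $\mu_0\{w\in\Delta\}>0$. By the ergodic
theorem, $\Lambda\cap(\Lambda-w)$ has positive density for $\mu_0$-a.e.\
$\Lambda$. Integrating over the components, we find that for $\mu$-a.e.\
$\Lambda$ there is $w\neq0$ with $\liminf R^{-2}r_{\Lambda_R}(w)>0$. This
implies {\bf (Rep)}. As $\mu$ is ergodic under $\SL_2(\R)$, Proposition
\ref{prop:c} applies.
\end{proof}

\section{Recovering the cut-and-project construction}\label{sec:lattice}

Meyer's theorem places a tame set inside finitely many translates of a
cut-and-project set. To obtain a measure on grids, we make this construction
canonical up to a compact group.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:a}, \ref{prop:b} and \ref{prop:c}, almost every
$\Lambda$ is tame. Fix a tame set.

\medskip
\textbf{Step 1: The lattice.}
Let $L$ be the group generated by $\Delta$, let $Y=L\otimes_\Z\R$, and let
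$\pi:Y\to\R^d$ be the linear extension of the inclusion of $L$. Let $\alpha$ be
given by Theorem \ref{thm:lagarias} for $X=\Delta$. Since $\Delta$ is relatively
dense, $\alpha$ is unique and $\pi\circ\alpha$ is the identity. For $w\in L$ put
$w^*=w\otimes1-\alpha(w)\in\ker\pi$.

Let $Y_0$ be the smallest subspace of $Y$ which contains $\alpha(\R^d)$ and is
spanned by elements of $L\otimes1$. Put
\[
L_0=\{w\in L:w\otimes1\in Y_0\},\qquad V=Y_0\cap\ker\pi.
\]
Then $Y_0=\alpha(\R^d)\oplus V$, so
\[
\LL=\{(w,w^*):w\in L_0\}
\]
is a lattice in $\R^d\oplus V$. It clearly satisfies {\bf (I)}. If {\bf (D)}
failed, there would be a nonzero linear functional on $Y_0$ which vanishes on
$\alpha(\R^d)$ and is integral on $L_0\otimes1$. Its kernel would contradict the
minimality of $Y_0$.

The image of $L$ in $Y/Y_0$ is discrete, and the image of $\Delta$ there is
bounded. So $\Lambda$ meets only finitely many cosets of $L_0$. Let
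$\Lambda^{(1)},\dots,\Lambda^{(J)}$ be its intersections with them.

\medskip
\textbf{Step 2: The window.}
One of the $\Lambda^{(j)}$ has positive upper density. By Lemma
\ref{lem:syndetic}, $\Delta_0=\Delta\cap L_0$ is relatively dense. The set
$\Delta_0^*$ is bounded.

Let $W'\subset V$ be bounded. If $w\in\Lambda(\LL,W')$ and $w_0$ is a nearest
point of $\Delta_0$, then $(w-w_0,w^*-w_0^*)$ belongs to a fixed bounded subset
of $\LL$. Hence
\begin{equation}\label{eq:commensurable}
\Lambda(\LL,W')\subset\Delta_0+X\quad\text{for some finite }X\subset L_0.
\end{equation}
Taking $W'$ open and using {\bf (D)}, we see that $\Delta_0^*$ spans $V$. There
is therefore a unique ellipsoid of least volume which is centered at $0$ and
contains $\Delta_0^*$. Call it $W$, and give $V$ the Euclidean norm with closed
unit ball $W$.

We have $\Delta_0\subset\Delta\cap\Lambda(\LL,W)$, and each
$\Lambda^{(i)}-\Lambda^{(j)}$ lies in a translate of $\Lambda(\LL,W+W)$.
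Together with \eqref{eq:commensurable}, this proves (ii).

\medskip
\textbf{Step 3: The grids.}
Choose $b_j\in\Lambda^{(j)}$. Let $z_j$ be the center of the smallest closed
ball containing $(\Lambda^{(j)}-b_j)^*$. This set lies in $W$, so the ball has
radius at most $1$. Put
\[
\LL_j=(b_j,-z_j)+\LL.
\]
Replacing $b_j$ by $b_j+w$ replaces $z_j$ by $z_j-w^*$, so $\LL_j$ does not
depend on the choice of $b_j$. We have
\[
\Lambda^{(j)}\subset\Lambda(\LL_j,W)\subset b_j+L_0,
\]
which gives (i).

\medskip
\textbf{Step 4: The measure.}
Let $m=\dim V$. A \emph{marking} of $\Lambda$ consists of a linear isometry
$V\to\R^m$ and an ordering of the sets $\Lambda^{(j)}$. The compact group
$\mathrm O(m)\times S_J$ acts simply transitively on markings, and a marking
turns the $\LL_j$ into a tuple of grids in $\R^{d+m}$. All these constructions
can be expressed by countably many Borel operations on an enumeration of
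$\Lambda$.

Translating $\Lambda$ leaves $\Delta$ unchanged and translates each $\LL_j$ by
the same vector. An element $g\in\SL_d(\R)$ induces an isomorphism $\tilde g$
from the space $Y$ of $\Lambda$ to that of $g\Lambda$. By uniqueness, the map
$\alpha$ of $g\Lambda$ is $\tilde g\alpha g^{-1}$, so that
$(gw)^*=\tilde g(w^*)$. Hence $\tilde g$ restricts to an isometry between the
two spaces $V$, and it carries markings to markings. For corresponding
markings, the grids of $g\Lambda$ are $g\LL_1,\dots,g\LL_J$.

It follows that $m$, $J$ and the covolume of $\LL$ are $F$-invariant, and so are
almost surely constant. Rescaling $\R^n$ by a constant makes the covolume equal
to one. Choose $\Lambda$ according to $\mu$, and then choose a marking
uniformly. This defines an $F$-invariant probability measure on
$\Cl(\R^d)\times\ALN_n^J$ satisfying (i) and (ii). Since $\mu$ is ergodic,
almost every ergodic component of this measure projects to $\mu$ and satisfies
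(i) and (ii). For such a component, (iii) follows from Theorems
\ref{thm:ratner} and \ref{thm:rsw}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dichotomy}]
By ergodicity and Theorem \ref{thm:main}(b), we may assume that
$\sep(\Lambda)=0$ almost surely. A given sequence of nonzero vectors contains a
horizontal vector after only countably many rotations. So by rotation
invariance, $\Delta$ almost surely contains vectors $(x_i,y_i)\to0$ with
$y_i\neq0$.

Let $O$ be an open ball about $e_1$. For large $i$ we have $u_t(x_i,y_i)\in O$
on an interval of length $\gg1/|y_i|$ inside $\{|t|\leq2/|y_i|\}$. By
\eqref{eq:gaps}, the event $\{\Delta\cap O=\varnothing\}$ is null. By
$\SL_2(\R)$-invariance the same holds for every nonempty open set $O$. Applying
this to a countable base shows that $\Delta$ is almost surely dense.
\end{proof}

\end{document}
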